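\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\ii}{\mathrm i}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\II}{\mathrm{II}_1}

\begin{document}

\title[The values of free entropy dimension]{The values of free entropy dimension on the generators of a von Neumann algebra}
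\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a Connes-embeddable tracial von Neumann algebra with separable predual, whose matrix summands $M_{k_i}(\mathbb C)$ have weights $\alpha_i$. Jung proved that if $M$ is hyperfinite, then every finite generating set has modified free entropy dimension $\Delta=1-\sum\alpha_i^2/k_i^2$. We find the set of values of $\delta_0$ on the generating sets of an arbitrary $M$. It is $\{\Delta\}$ if every $\II$ factor summand of $M$ is strongly $1$-bounded, and it is $[\Delta,\infty)$ otherwise. In particular, strong $1$-boundedness of a $\II$ factor is necessary as well as sufficient for $\delta_0$ to be independent of the generators. When it fails, the generating $n$-tuples, $n\ge2$, take exactly the values in $[1,n]$, and a generic $n$-tuple takes the value $n$.
\end{abstract}

\maketitle

\section{Introduction}

A finite family of self-adjoint operators in a tracial von Neumann algebra can often be imitated, in the sense of moments, by large matrices. Voiculescu \cite{V2,V3} called such matrices microstates. He measured their abundance by a normalized Minkowski dimension $\delta_0$, the modified free entropy dimension. This number led to the proofs that free group factors have no Cartan subalgebras \cite{V3} and are prime \cite{Ge}. It is attached to a family of operators, and one would like to know for which algebras it is the same on all generating families.

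Jung \cite{J1} showed that this is so for hyperfinite algebras, and he computed the common value. Further examples come from Cartan subalgebras, tensor products and property (T) \cite{V3,GS,JS}. Jung later isolated a general sufficient condition, strong $1$-boundedness \cite{J3}, which Hayes \cite{H} expressed as the finiteness of an invariant $h(M)$. In the other direction, two recent preprints of OpenAI \cite{O1,O2} show that $\delta_0$ can depend on the generators. The isomorphism of the free group factors in \cite{O1} produces generators of $L(F_2)$ of every integer dimension $n\ge2$.

These results leave open what happens in a general algebra that is not strongly $1$-bounded. Hayes, Jekel and Kunnawalkam Elayavalli \cite[\S1.1]{HJK} point out the gap between strong $1$-boundedness and the a priori weaker condition that $\delta_0\le1$ on all generators. In this paper we show that for factors there is no gap, and we determine all values of $\delta_0$ for every algebra.

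\subsection{Definitions and Properties}
Throughout, $M$ has separable predual and a faithful normal tracial state $\tau$, and $(M,\tau)$ embeds into an ultrapower of the hyperfinite $\II$ factor. Without the last assumption $\delta_0=-\infty$ on all generators. Tuples are finite and generators are self-adjoint.

Write $\tr$ for the normalized trace on $M_N=M_N(\mathbb C)$ and $\|\cdot\|_p$ for the norms given by $\tr$ or $\tau$. The norm of a tuple is the largest norm of an entry. Let $K_\epsilon(S)$ be the least number of sets of $\|\cdot\|_2$-diameter at most $\epsilon$ that cover $S$.

For a self-adjoint tuple $X$ in $M$, the microstate space $\Gamma_R(X;l,N,\gamma)$ consists of the self-adjoint tuples in $M_N$ of norm at most $R$ whose moments up to order $l$ are within $\gamma$ of those of $X$. Projecting the microstates of $(Y,X)$ to the $Y$ coordinates gives $\Gamma_R(Y:X;l,N,\gamma)$. For $R$ exceeding the norms involved put
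\begin{gather*}
\K_\epsilon(Y:X)=\inf_{l,\gamma}\limsup_{N\to\infty}N^{-2}\log K_\epsilon(\Gamma_R(Y:X;l,N,\gamma)),\\
\delta_0(Y:X)=\limsup_{\epsilon\to0}\frac{\K_\epsilon(Y:X)}{|\log\epsilon|}.
\end{gather*}
If $X$ is empty we omit it; by \cite{J2} the result is Voiculescu's $\delta_0(Y)$. If $X$ generates $M$ we write $\delta_0(Y:M)$, which depends on neither $X$ nor $R$. The following facts are standard. The third comes from Voiculescu's one variable formula, and the others from approximating elements of $M$ by bounded functions of $X$.
\begin{itemize}
\item[(P1)] $\delta_0(Y:M)\le\delta_0(Y)\le n$ for an $n$-tuple $Y$. The first inequality is an equality if $Y$ generates $M$.
\item[(P2)] $\delta_0(Y:M)\le\delta_0(Y,Z:M)\le\delta_0(Y:M)+\delta_0(Z:M)$. The first inequality is an equality if $Z$ is obtained from $Y$ by polynomials and Lipschitz functional calculus.
\item[(P3)] $\delta_0(y)\le2\theta$ if the support of $y$ has trace at most $\theta$.
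\item[(P4)] If $X$ generates $M$ and $\|Y-Y'\|_2<\epsilon/4$, then $\K_{\epsilon/2}(Y':X)\ge\K_\epsilon(Y:X)$.
\end{itemize}

Let $K^{\rm orb}_\epsilon$ be the covering number for the pseudometric $\min_{v\in U(N)}\|v\xi v^*-\xi'\|_2$. Using it in place of $K_\epsilon$ turns $\K_\epsilon(X)$ into a number $h_\epsilon(X)$. For diffuse $M$ and a generating tuple $X$, the $1$-bounded entropy $h(M)=\sup_\epsilon h_\epsilon(X)$ does not depend on $X$ or on $R\ge\|X\|$. The algebra is \emph{strongly $1$-bounded} exactly when $h(M)<\infty$; see \cite[Appendix A]{H} and \cite[\S2]{HJK}. In that case $\delta_0\le1$ on all generators \cite{J3}.

\subsection{Results}
Write $M=M_0\oplus\bigoplus_iM_{k_i}$, where $M_0$ is diffuse or zero, and let $\alpha_i$ be the trace of the unit of $M_{k_i}$. Put
\[
\Delta(M)=1-\sum_i\frac{\alpha_i^2}{k_i^2},\qquad
\cD(M)=\{\delta_0(X):X\text{ generates }M\}.
\]
Jung \cite[Theorem 6.7 and Corollary 6.8]{J1} proved that
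\begin{equation}\label{jung}
\cD(M)\subset[\Delta(M),\infty),\quad\text{and}\quad \cD(M)=\{\Delta(M)\}\text{ if $M$ is hyperfinite.}
\end{equation}
Our main result, Theorem \ref{main}, is that for every $M$
\[
\cD(M)=\begin{cases}
\{\Delta(M)\}&\text{if all $\II$ factor direct summands are strongly $1$-bounded,}\\
[\Delta(M),\infty)&\text{otherwise.}
\end{cases}
\]
The first line follows readily from the work cited above; the second is new. Together they identify all algebras for which Jung's formula holds, and they show that his lower bound is always attained. For a $\II$ factor that is not strongly $1$-bounded we can also fix the number of generators. Theorem \ref{ntuples} says that for $n\ge2$
\[
\{\delta_0(x_1,\dots,x_n):x_1,\dots,x_n\text{ generate }M\}=[1,n],
\]
and that the value $n$ is generic in the sense of Baire.

Some steps use the recent solution of the generator problem, which is \cite[Theorem 1.2]{O2} combined with Willig's reduction \cite{W}:
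\begin{itemize}
\item[(G)] Every von Neumann algebra with separable predual is generated by two self-adjoint elements.
\end{itemize}
For a finitely generated $M$ we need (G) only to locate the left end of the half-line and to prescribe the number of generators. The characterization of the algebras on which $\delta_0$ is constant uses neither \cite{O1} nor \cite{O2}.

The main difficulty is the following. The hypothesis $h(M)=\infty$ lets $h_\epsilon(X)$ diverge arbitrarily slowly, while $\delta_0>1$ requires growth proportional to $|\log\epsilon|$. So entropy that is spread over many scales must be collected at one scale. Long words magnify small differences between microstates, and this allows us to trade precision for additional elements. We obtain a tuple $W$ of $m$ unitaries which has more entropy at precision $1/m$ than any $\log^2m$ unitaries have at a far finer precision. We then form random linear combinations $z$ of products $uwu'$, where $w\in W$ and $u,u'$ are words in a short expanding tuple. Think of a microstate for $z$ as a message about the microstate for $W$. By the choice of $W$ the message cannot be decoded. An integration by parts shows that in this situation the channel carrying it runs at almost full capacity, and so $z$ has almost full dimension.

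Section 2 fixes notation. Section 3 contains the upper bounds. Sections 4, 5 and 6 produce a suitable family of microstates, the tuple $W$, and the expanding tuple. Section 7 proves the lower bound for factors. Section 8 deduces the main theorems, and Section 9 lists some consequences. The Addendum proves the facts about Gaussian channels used in Section 7.

\section{Definitions and notation}

The letter $C$ denotes universal constants. By volume comparison, a ball of radius $R\ge\epsilon$ in a real normed space of dimension $D$ is covered by $(5R/\epsilon)^D$ sets of diameter at most $\epsilon$. A matrix of rank $q$ is the product of an $N\times q$ contraction and a $q\times N$ matrix with the same Hilbert--Schmidt norm. Covering both factors gives, for $\epsilon\le1$,
\begin{equation}\label{rank}
K_\epsilon\{x\in M_N:\|x\|_2\le1,\ \operatorname{rank}x\le\theta N\}\le(C/\epsilon)^{4\theta N^2}.
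\end{equation}

In the rest of this section and in Sections 4--7, $M$ is a $\II$ factor with $h(M)=\infty$, and $X$ is a generating tuple of contractions. Let $\cA$ be the universal unital $C^*$-algebra on $|X|$ self-adjoint contractions, so that contractive microstates are representations of $\cA$. For each $r$ fix a unital copy of $M_r$ in $M$, and let $\cA_r=\cA*M_r$ be the full unital free product. We use the same letter for an element of $\cA_r$ and for its image in $M$.

An \emph{$r$-model} $\Omega$ is a family of nonempty sets $\Omega_N$, indexed by infinitely many multiples $N$ of $r$. The set $\Omega_N$ consists of unital representations $\pi:\cA_r\to M_N$ with $\pi(c)=c\otimes1$ for $c\in M_r$, and we require
\[
\sup_{\pi\in\Omega_N}|\tr\pi(x)-\tau(x)|\to0\qquad(x\in\cA_r).
\]
Given a model and a tuple $Y$ in $\cA_r$, set
\[
H(Y,\epsilon)=\limsup_NN^{-2}\log K_\epsilon\{\pi(Y):\pi\in\Omega_N\}.
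\]
For self-adjoint $Y$ of norm at most $R$ we have $H(Y,\epsilon)\le\K_\epsilon(Y:X)$. Let $P(k,\epsilon)$ be the supremum of $H(U,\epsilon)$ over all tuples $U$ of at most $k$ unitaries of $\cA_r$, and put $P(m)=P(m,1/m)$. Then $P(m)\le2m\log(5m)$. We pass from self-adjoint contractions to unitaries by the inequality $\|x-x'\|_2\le2\|e^{\ii x}-e^{\ii x'}\|_2$.

A model is \emph{ergodic} if for each $\epsilon>0$ there is a finitely supported probability measure $\mu$ on the unitary group of $\cA$ such that
\[
\Big\|\int\pi(u)c\pi(u)^*\,d\mu(u)-\tr c\Big\|_2\le\epsilon
\]
for all large $N$, all $\pi\in\Omega_N$ and all contractions $c\in M_N$.

We identify $M_N\otimes M_N^{\rm op}$ with the complex linear operators on $(M_N,\|\cdot\|_2)$, and normalize $\tr$ and $\|\cdot\|_2$ there too. Let $\cW$ be a finite irreducible subgroup of $U(r)$. The average $E$ of $\Ad\gamma$ over $\gamma\in\cW$ is the conditional expectation onto $\cB=1\otimes M_{N/r}$. For a tuple $V$ of unitary matrices put
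\[
T_V=\frac12+\frac1{4|V|}\sum_{v\in V}(\Ad v+\Ad v^*).
\]
Then $0\le T_V\le1$. If $c$ is a contraction, so is $c'=(ET_VE)^Lc\in\cB$, and
\begin{equation}\label{lazy}
\sum_{v\in V}\|[v,c']\|_2^2=4|V|\langle(1-ET_VE)c',c'\rangle\le2|V|/L .
\end{equation}

\section{Upper Bound}

In this section $M$ is arbitrary. We show that the bound $\delta_0\le\Delta(M)$ holds for all generators if the factor summands are strongly $1$-bounded, and for some generators in every case. The first assertion is a routine matter of direct sums; compare \cite[\S3]{J1} and \cite[\S4]{HJK}.

\begin{lemma}\label{central}
Let $X$ generate $M$, and let $e_1,\dots,e_k$ be nonzero central projections with sum $1$ and traces $\beta_i$. Computing $\delta_0(Xe_i)$ in $Me_i$, we have
\[
\delta_0(X)\le1-\sum_i\beta_i^2(1-\delta_0(Xe_i)).
\]
\end{lemma}

\begin{proof}
The $e_i$ are approximated by polynomials in $X$. So a good enough microstate for $X$ is within $\epsilon$ of some $v(\xi_1\oplus\dots\oplus\xi_k)v^*$. Here $\xi_i$ is a microstate for $Xe_i$ of any prescribed quality, and its size $N_i$ has $N_i/N$ as near $\beta_i$ as we wish. The set of these direct sums is invariant under $\prod U(N_i)$. At the price of an error $O(\epsilon)$ we may therefore take $v$ from an operator norm $\epsilon$-net of $U(N)/\prod U(N_i)$. By Szarek's estimate (\cite{Sz}, \cite[Lemma 3.5]{J1}) there is such a net with at most $(C/\epsilon)^{N^2-\sum N_i^2}$ points. Hence, with $C'$ independent of $\epsilon$,
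\[
\K_{C'\epsilon}(X)\le\Big(1-\sum\beta_i^2\Big)\log(C/\epsilon)+\sum\beta_i^2\,\K_\epsilon(Xe_i).
\]
Divide by $|\log\epsilon|$ and let $\epsilon\to0$.
\end{proof}

\begin{corollary}\label{sb}
If every $\II$ factor direct summand of $M$ is strongly $1$-bounded, then $\delta_0(X)\le\Delta(M)$ for every generating tuple $X$.
\end{corollary}

\begin{proof}
Given $\theta>0$, partition $1$ into finitely many minimal central projections and finitely many central projections of trace at most $\theta$. Any given finite set of matrix summands can be included among the former. A summand $M_{k_i}$ has $\delta_0=1-k_i^{-2}$ by \eqref{jung}, and a $\II$ factor summand has $\delta_0\le1$. The remaining pieces add at most $|X|\theta$ to the bound in Lemma \ref{central}.
\end{proof}

We shall use a familiar way of storing generators in a matrix.

\begin{lemma}\label{encode}
Let $(e_{ij})_{i,j\le k}$ be matrix units in $M$ with $\sum e_{ii}=1$, and let $c_1,\dots,c_k$ generate $e_{11}Me_{11}$. Put $x=\sum_ie_{i1}(\lambda_i+\kappa c_i)e_{1i}$, where the $\lambda_i$ are distinct reals and $\kappa>0$ is small. If $x'=x'^*$ and $e_{11}x'e_{jj}$ has polar part $e_{1j}$ for all $j\ge2$, then $(x,x')$ generates $M$.
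\end{lemma}

\begin{proof}
The $e_{ii}$ are spectral projections of $x$. From $x'$ we then recover the $e_{ij}$, and from $x$ the $c_i$.
\end{proof}

\begin{lemma}\label{minimal}
If $M$ is of type $\II$, it has a generating pair with $\delta_0=1$.
\end{lemma}

\begin{proof}
Fix a unital hyperfinite $\II$ subfactor $\cR\subset M$. For a nonzero projection $e\in\cR$ let $B_e$ be the set of pairs of self-adjoint contractions in $eMe$. By (G), $B_e$ contains a pair which generates $M$ together with $\cR$.

We choose projections $e_1\ge e_2\ge\cdots$ in $\cR$ with $\tau(e_1)=1/4$ and $\tau(e_j)\to0$, such pairs $y_j\in B_{e_j}$, and maps
\[
F_j:B_{e_{j+1}}\to B_{e_j},\qquad F_j(y)=y+(e_j-e_{j+1})\,\phi(Q_j(y))\,(e_j-e_{j+1}).
\]
Here $\phi$ is truncation to $[-1,1]$, and $Q_j$ is a pair of self-adjoint polynomials with coefficients in $\cR$. Once $y_j$ is known, we take $e_{j+1}$ small, then $y_{j+1}$, and then $Q_j$ with $Q_j(y_{j+1})$ close to $y_j$. This makes $\epsilon_j=\|F_j(y_{j+1})-y_j\|_2$ as small as we like.

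Put $y_{j,k}=F_j\circ\dots\circ F_{k-1}(y_k)$. The $F_j$ are $\|\cdot\|_2$-Lipschitz, so if the $\epsilon_k$ decrease fast enough the limits $y_{j,\infty}$ exist. Then $y:=y_{1,\infty}$ equals $F_1\circ\dots\circ F_{j-1}(y_{j,\infty})$ for every $j$. Since $e_ky_{1,k}e_k=y_k$, the pair $y_{1,k}$ generates $M$ with $\cR$. Fix a $\|\cdot\|_2$-dense sequence in $M$. At stage $k$ choose polynomials in $y_{1,k}$ over $\cR$ that approximate its first $k$ terms within $1/k$. Take $\epsilon_k,\epsilon_{k+1},\dots$ so small that these polynomials, evaluated at $y$, are within $2/k$. Then $W^*(\cR,y)=M$.

Let $Z$ be a self-adjoint tuple in $\cR$. Enlarge it to a tuple $Z'$ in $\cR$ whose span contains the coefficients of $F_1,\dots,F_{j-1}$. By (P1)--(P3) and \eqref{jung},
\[
\delta_0(Z,y:M)\le\delta_0(Z',y_{j,\infty}:M)\le1+4\tau(e_j).
\]
So $\delta_0(Z,y:M)\le1$. Finally apply Lemma \ref{encode} to $4\times4$ matrix units in $\cR$ with $e_{11}=e_1$. Take for the $c_i$ the pair $y$ and two generators of $e_1\cR e_1$, and let $x'=\sum_{j\ge2}(e_{1j}+e_{j1})$. The pair $(x,x')$ is polynomial in $y$ and $\cR$, so $\delta_0(x,x')\le1$. Equality follows from \eqref{jung}.
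\end{proof}

\begin{theorem}\label{attained}
$\Delta(M)\in\cD(M)$ for every $M$.
\end{theorem}

\begin{proof}
Let $e$ be the central projection of the type I part, which is hyperfinite. Take $e$, any generators of $Me$, and the generators of $M(1-e)$ from Lemma \ref{minimal}. By Lemma \ref{central} and \eqref{jung}, this tuple has dimension at most $1-\tau(e)^2(1-\Delta(Me))=\Delta(M)$; a zero summand is simply omitted. The reverse inequality is \eqref{jung}.
\end{proof}

\section{Ergodic Models}

We return to a factor with $h(M)=\infty$. Entropy is quadratic in the size of the matrices, so microstates that nearly split as direct sums carry less of it. This is the principle behind Voiculescu's estimates for almost central projections \cite{V3}. We use it to discard such microstates.

Use the cutoff $R=1$ in this section. Let $\epsilon$ be a point of continuity of the monotone function $\epsilon\mapsto h_\epsilon(X)$, with $h_\epsilon(X)>0$. Call a microstate $\xi$ \emph{$(\theta,\kappa)$-reducible} if $\|[p,\xi]\|_2\le\kappa$ for some projection $p$ with $\theta\le\tr p\le1-\theta$.

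\begin{lemma}\label{reducible}
For $0<\theta\le1/2$ there are $\kappa,l,\gamma$ such that the sets $Z_N$ of $(\theta,\kappa)$-reducible elements of $\Gamma_1(X;l,N,\gamma)$ satisfy
\[
\limsup_NN^{-2}\log K_\epsilon^{\rm orb}(Z_N)<h_\epsilon(X).
\]
\end{lemma}

\begin{proof}
By continuity there are $\epsilon'<\epsilon$ and $l',\gamma'$ such that for large $N$
\[
\log K^{\rm orb}_{\epsilon'}(\Gamma_1(X;l',N,\gamma'))\le(1+\theta)h_\epsilon(X)N^2 .
\]
If a projection $p$ in a matrix ultraproduct commutes with a copy of $M$, then $x\mapsto\tr(px)$ is a multiple of $\tau$, since $M$ is a factor. Hence, for suitable $\kappa,l,\gamma$, the two compressions $\xi_1,\xi_2$ of any $\xi\in Z_N$ are $(l',\gamma')$-microstates. For small $\kappa$ we also have $\|\xi-\xi_1\oplus\xi_2\|_2<(\epsilon-\epsilon')/2$. The sizes satisfy $N_1^2+N_2^2\le(1-\theta)N^2$, and there are fewer than $N$ choices for them. Covering the summands separately bounds the $\limsup$ by $(1-\theta^2)h_\epsilon(X)$.
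\end{proof}

\begin{lemma}\label{ergodic}
For every $K>0$ there is an $m_*$ such that, for every $r$, some ergodic $r$-model has $P(m_*)>K$.
\end{lemma}

\begin{proof}
Take $\epsilon$ as above with $h_\epsilon(X)>K$. Removing finitely many of the sets in Lemma \ref{reducible} from a microstate space leaves an orbital growth rate of at least $h_\epsilon(X)$. A diagonal argument gives a $1$-model with orbital growth rate at least $h_\epsilon(X)$ and the following property: for each $\theta$ there is a $\kappa$ such that, for large $N$, no member of $\Omega_N$ is $(\theta,\kappa)$-reducible.

Projections lift from ultraproducts. So every embedding of $M$ into a matrix ultraproduct that is obtained from this model has trivial relative commutant. Let $U=e^{\ii X}$, entry by entry. By \eqref{lazy} with $r=1$, the contractions $T_{\pi(U)}^Lc$ asymptotically commute with $\pi(U)$ as $L\to\infty$. They are therefore uniformly close to $\tr c$ when $L$ and $N$ are large, since otherwise we would get a nonscalar element of a relative commutant. Thus the model is ergodic.

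Now fix $r$. Enlarge each $N$ to a multiple of $r$ by adding a zero block of size less than $r$ to $\pi(X)$. Moments and orbital distances change by $o(1)$, and ergodicity persists. Approximate the matrix units of $M_r\subset M$ by contractions of $\cA$, with accuracy improving slowly with $N$. Their images under $\pi$ are, uniformly in $\pi$, within $o(1)$ of an exact unital system of matrix units. Conjugate $\pi$ so that this system is the standard one, and extend $\pi$ to $\cA_r$. The result is an ergodic $r$-model. A set of orbitally $\epsilon/2$-separated microstates has become $\epsilon/3$-separated in $\|\cdot\|_2$, so $H(U,\epsilon/7)\ge h_\epsilon(X)$. Any $m_*\ge\max(|X|,7/\epsilon)$ will do.
\end{proof}

\section{Choice of a Scale}

A word in which a unitary occurs $L$ times magnifies most small perturbations of that unitary by about $\sqrt L$. This effect also drives the constructions in \cite{O1,O2}. Here we use it to compare covering numbers at different precisions. As in \cite[\S3]{HJK}, errors of small rank are paid for with a little entropy. Fix an $r$-model.

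\begin{lemma}\label{words}
Let $u\in\cA_r$ be unitary, $L\ge1$ and $1\le k'\le r$. There are $\gamma_{ij}\in\cW$, for $i\le k'$ and $j\le L$, with the following property. Put $g_{ij}=\gamma_{i1}u\gamma_{i2}\cdots u\gamma_{ij}$. For large $N$ and each $\pi\in\Omega_N$, the operators $\Lambda_i=\sum_j\Ad\pi(g_{ij})$ satisfy
\[
\max_i\|\Lambda_i\zeta\|_2^2\ge\tfrac L2\|\zeta\|_2^2
\]
for all $\zeta$ in a subspace $F\subset M_N$ of complex codimension at most $50N^2/k'$.
\end{lemma}

\begin{proof}
Choose the $\gamma_{ij}$ independently and uniformly. Work first in $M\bar\otimes M^{\rm op}$, with $\Ad g=g\otimes g^*$. There $E$ is a projection of trace $r^{-2}$. For fixed $i$, the contractions $d_j=\Ad(g_{ij})(1-E)$ are martingale differences with $d_j^*d_j=1-E$. Their partial sums $S_{ij}$ therefore satisfy $\E S_{ij}^*S_{ij}=j(1-E)$. In the expansion of the fourth power the terms linear in the last difference have mean zero. H\"older's inequality then gives
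\[
\E\|S_{i,j+1}\|_4^4\le\E\|S_{ij}\|_4^4+6j+4\sqrt j+1,
\]
so $\E\|S_{iL}\|_4^4\le11L^2$. By independence in $i$, the operator $S=(k'L)^{-1}\sum_iS_{iL}^*S_{iL}$ satisfies $\|S-(1-E)\|_2^2\le11/k'$ for some choice of the $\gamma_{ij}$.

The element $S$ comes from the algebraic tensor product $\cA_r\odot\cA_r^{\rm op}$. So for large $N$ its image under every $\pi\otimes\pi^{\rm op}$ satisfies the same bound with $12$ in place of $11$. Let $F$ be the spectral subspace of this image for $[1/2,\infty)$. It lies in the range of $1-E$, and its codimension is at most $(48/k'+r^{-2})N^2$.
\end{proof}

\begin{lemma}\label{amplify}
For $0<\epsilon<1/C$ and positive integers $k$ and $k'\le r$,
\[
P(k,\epsilon^{10/9})\le P(k(k'+1),\epsilon)+Ck\big(1/k'+k'\sqrt\epsilon\,\big)|\log\epsilon|.
\]
\end{lemma}

\begin{proof}
Let $U$ be a $k$-tuple of unitaries and $L=\lfloor\epsilon^{-1/4}\rfloor$. For each $u\in U$ adjoin to $U$ the $k'$ words $w_i=g_{iL}u$ from Lemma \ref{words}. Consider a subset of $\Omega_N$ on which the enlarged tuple has diameter at most $\epsilon$, and fix a member $\pi$. We subdivide this subset once for each $u\in U$.

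For another member $\pi'$ write $\pi'(u)=(1+\xi)\pi(u)$, so that $\|\xi\|_2\le\epsilon$. Then
\[
\pi'(w_i)\pi(w_i)^*=\prod_{j=1}^L\big(1+\pi(g_{ij})\xi\pi(g_{ij})^*\big)=1+\Lambda_i\xi+\rho_i ,
\]
which defines $\rho_i$. The factors are unitary, so telescoping gives $\|\rho_i\|_1\le L^2\epsilon^2\le\epsilon^{3/2}$ and $\|\rho_i\|_2\le2L\epsilon\le1$. Split $\rho_i=\rho_i'+\rho_i''$ according to its singular values, with $\|\rho_i'\|\le\epsilon$ and $\operatorname{rank}\rho_i''\le\sqrt\epsilon N$.

Subdivide so that on each piece every $\rho_i''$ varies by at most $\epsilon$, and the component of $\xi$ in $F^\perp$ varies by at most $\epsilon^2$. By \eqref{rank} this requires at most $(C/\epsilon)^{(4k'\sqrt\epsilon+100/k')N^2}$ pieces. If $\zeta$ is the difference of two values of $\xi$ on one piece, then $\|\Lambda_i\zeta\|_2\le4\epsilon$. Since $\|\Lambda_i\|\le L$, the component $\zeta_F$ in $F$ satisfies $\|\Lambda_i\zeta_F\|_2\le5\epsilon$ for all $i$. Hence $\|\zeta\|_2\le5\epsilon\sqrt{2/L}+\epsilon^2\le\epsilon^{10/9}$.
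\end{proof}

\begin{corollary}\label{scale}
Let $a,m_0\in\mathbb N$ and a function $r_0:\mathbb N\to\mathbb N$ be given. There are $m\ge m_0$, $r\ge r_0(m)$, an ergodic $r$-model, a number $P_*\ge0$ and an $m$-tuple $W$ of unitaries in $\cA_r$ such that
\[
H(W,1/m)>P_*+\frac2{\log m},\qquad P(\log^2m,m^{-a})<P_*+\frac1{2\log m}.
\]
\end{corollary}

\begin{proof}
We first show that the second inequality holds with $P_*=P(\sqrt m)$ in every $r$-model, if $m$ is large in terms of $a$ and $r\ge m$. Fix $q$ with $(10/9)^q\ge2a$. Start with $\lfloor\log^2m\rfloor$ unitaries and precision $m^{-(10/9)^q/2}$. Apply Lemma \ref{amplify} $q$ times, each time with $k'=k\lceil\log m\rceil^3$, where $k$ is the current number of unitaries. That number stays below a fixed power of $\log m$, and the precision ends at $m^{-1/2}$. The total loss is $O_a(\log^{-2}m)$, which proves the claim.

Increase $m_0$ so that the claim holds for $m\ge m_0$ and $\log m_0\ge2$. Apply Lemma \ref{ergodic} with $K=2m_0\log(5m_0)+1$. Put $m_j=m_0^{2^j}$ and choose $J$ with $m_J\ge m_*$. Only now choose $r$, larger than all $m_j$ and $r_0(m_j)$ with $j\le J$. In the resulting model $P(m_J)>P(m_0)+1$. Since $\sum_{j\ge1}2/\log m_j\le1$, some $m=m_j$ with $1\le j\le J$ satisfies $P(m)>P(\sqrt m)+2/\log m$.
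\end{proof}

\section{Mixing}

Ergodicity gives no bound on the number of unitaries needed to average a matrix. We now show that positive entropy does give one. The reason is that $\cB$ has dimension only $N^2/r^2$. Obstructions to mixing that lie in $\cB$ can be listed at negligible cost, and too many of them would confine the microstates to a small subspace.

Throughout this section $b\in\mathbb N$ is fixed, $m$ is large in terms of $b$, and
\[
\theta=m^{-3},\qquad\lambda=m^{-4b-5},\qquad b'=14(4b+5).
\]
We assume that $r$ exceeds a bound $r_0(m,b)$, which is specified in the next proof. Let $\Omega$ be an ergodic $r$-model and $W=(w_1,\dots,w_m)$ a tuple of unitaries. Suppose that for infinitely many $N$ we have finite sets $S_N\subset\Omega_N$ with $|S_N|\ge e^{N^2/\log m}$ and
\begin{equation}\label{separated}
\|\pi(W)-\pi'(W)\|_2>1/(2m)\qquad(\pi\ne\pi'\text{ in }S_N).
\end{equation}

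\begin{lemma}\label{gap}
After passing to a subsequence of $N$, and to subsets containing a fixed positive proportion of each $S_N$, there is a tuple $V$ of at most $b'\log m$ unitaries in $\cA_r$ with the following property. If $\pi\in S_N$ and $c\in\cB$ is a self-adjoint contraction with $\|[c,\pi(V)]\|_2\le\lambda^4$, then $\|c-\tr c\|_2\le4\sqrt{\lambda/\theta}$.
\end{lemma}

\begin{proof}
For self-adjoint $c$ put $D_c=(c\otimes1-1\otimes c)^2$, so that $\langle D_cx,x\rangle=\|[c,x]\|_2^2$. Let
\[
\mathcal Q=\{Q\in M_N\otimes M_N^{\rm op}:0\le Q\le1,\ \tr Q=\theta\}.
\]
For $\pi\in S_N$ and $i\le m$, let $\mathcal C$ be the set of self-adjoint contractions $c\in\cB$ with $\|[c,\pi(w_i)]\|_2\le\lambda^4$. By the minimax theorem one of the following holds.
\begin{itemize}
\item[(a)] Some $Q\in\mathcal Q$ has $\tr(QD_c)\le\lambda$ for all $c\in\mathcal C$.
\item[(b)] Some convex combination $D$ of the $D_c$, $c\in\mathcal C$, has $\tr(QD)\ge\lambda$ for all $Q\in\mathcal Q$.
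\end{itemize}

\emph{Few $\pi$ satisfy (b) for all $i$.} Suppose (b) holds. By random sampling, $D$ is within $\lambda/2$ in $\|\cdot\|_2$ of an average of $q=64\lambda^{-2}$ of the $D_c$. Replace each of these $c$ by a nearest point of a fixed operator norm $\lambda^4$-net in the self-adjoint unit ball of $\cB$. The new average $D'$ satisfies
\[
\tr(QD')\ge\lambda/4\quad(Q\in\mathcal Q),\qquad\langle D'\pi(w_i),\pi(w_i)\rangle\le9\lambda^8 .
\]
Let $F$ be the spectral subspace of $D'$ for $[0,\lambda/4]$. The first inequality gives $\dim F<\theta N^2$, and the second puts $\pi(w_i)$ within $6\sqrt\lambda$ of $F$. There are at most $(5\lambda^{-4})^{qN^2/r^2}$ possibilities for $D'$. We choose $r_0(m,b)$ so that this is at most $e^{\theta N^2}$. Thus the unitaries $\pi(w_i)$ for which (b) holds are covered by $(Cm)^{2\theta N^2}$ sets of diameter at most $1/(2m)$. By \eqref{separated}, at most $(Cm)^{2m\theta N^2}\le e^{N^2/m}$ members of $S_N$ satisfy (b) for all $i$. Discard them.

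\emph{From (a) to the tuple $V$.} Fix a remaining $\pi$, and $i$ and $Q$ as in (a). Write
\[
\tr(QD_c)=2\tr(f_0c^2)-2\beta(c,c),\qquad\beta(c,c')=\tr(Q(c\otimes c')),
\]
where $f_0$ is a positive contraction of trace $\theta$. On self-adjoint matrices $\beta$ is a real bilinear form of Hilbert--Schmidt norm at most $1$. Take its singular value decomposition $\beta(c,c')=\sum_js_j\tr(cf_j)\tr(c'f_j')$. Since $|\beta(c,c')|\le\|c\|_1\|c'\|_1$, each $s_jf_j$ is a contraction. Let $\mathcal L$ be the list consisting of $f_0$ and the at most $\lambda^{-2}$ matrices $s_jf_j$ with $s_j>\lambda$.

Let $\mu$ be the measure given by ergodicity for the tolerance $\lambda^9$. Replace every $f\in\mathcal L$ by $\frac12(f+\pi(u)f\pi(u)^*)$, with one $u$ drawn from $\mu$. This changes $\Sigma=\sum_f\|f-\tr f\|_2^2$ into a quantity whose mean is at most $\frac12\Sigma+\frac12|\mathcal L|\lambda^9$. Make a choice that achieves this bound, and do so $\ell=\lceil9\log_2(1/\lambda)\rceil$ times. We get $u_1,\dots,u_\ell\in\operatorname{supp}\mu$ such that the composition $\Phi$ of the maps $\frac12(1+\Ad\pi(u_j))$ satisfies
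\[
\|\Phi f-\tr f\|_2\le\lambda^3/2\qquad(f\in\mathcal L).
\]
Put $V=(w_i,u_1,\dots,u_\ell)$.

Let $c$ be as in the statement, and put $c_0=(c-\tr c)/2\in\mathcal C$. For $x=c_0$ and $x=c_0^2$ we have $\|\Phi^*x-x\|_2\le\ell\lambda^4$. Hence $|\tr(fx)-\tr f\tr x|\le\lambda^3$ for $f\in\mathcal L$. It follows that $|\beta(c_0,c_0)|\le2\lambda$ and $\tr(f_0c_0^2)\ge\theta\|c_0\|_2^2-\lambda^3$. Now (a) gives $2\theta\|c_0\|_2^2\le7\lambda$, as required.

Finally, $V$ ranges over a finite set that does not depend on $N$ or $\pi$. The pigeonhole principle makes it constant.
\end{proof}

Put $L=m^{b'}$, and let $\nu$ be the law of the random word
\[
\gamma_0v_1\gamma_1\cdots v_L\gamma_L .
\]
The letters are independent, and the $\gamma_j$ are uniform in $\cW$. Each $v_j$ is $1$ with probability $1/2$, and otherwise is a uniformly chosen entry of $(V,V^*)$. The measure $\nu$ is finitely supported and invariant under the adjoint.

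\begin{corollary}\label{mixing}
For $\pi\in S_N$ let $\Psi_\pi=\int\Ad\pi(u)\,d\nu(u)$. There is a projection $p_\pi\in\cB$ with $\tr p_\pi\ge1-m^{-b}$ such that
\[
\|p_\pi(\Psi_\pi(c)-\tr c)p_\pi\|_2\le m^{-b}\|c\|_2\qquad(c\in M_N).
\]
\end{corollary}

\begin{proof}
We have $\Psi_\pi=(ET_{\pi(V)}E)^L$. By \eqref{lazy} and Lemma \ref{gap}, the map $\Psi_0=\Psi_\pi-\tr$ satisfies $\|\Psi_0c\|_2\le\eta\|c\|$, where $\eta=8\sqrt{\lambda/\theta}\le m^{-2b}/2$. The noncommutative little Grothendieck inequality \cite[Appendix]{Haa} says that a bounded map $T$ from a $C^*$-algebra to a Hilbert space satisfies $\|Tc\|^2\le\|T\|^2(\phi(c^*c)+\psi(cc^*))$ for some states $\phi,\psi$. Apply it to $\Psi_0$ on $\cB$. Let $p$ be the spectral projection of the density of $\phi+\psi$ for $[0,1/\eta]$. Then $\tr(1-p)\le2\eta$, and $\|\Psi_0(pcp)\|_2^2\le2\eta\|c\|_2^2$ for $c\in\cB$. Since $\Psi_0=\Psi_0E$, the same holds for $c\in M_N$. The operator $\Psi_0$ is self-adjoint on $L^2(M_N)$, so taking adjoints finishes the proof.
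\end{proof}

\section{Lower Bound for Factors}

We now perturb a given tuple so that it has almost full dimension at some small scale. We need two elementary facts about mutual information.
\begin{itemize}
\item[(I1)] Let $O=F+G$, where $G$ is a standard Gaussian vector independent of $(\pi,F,Z)$. Then $I(\pi;O\mid Z)\le\frac12\E|F-F_0|^2$ for every function $F_0$ of $Z$.
\item[(I2)] (Fano) If $\pi$ is uniform on $S$, a guess based on $O$ is correct with probability at most $(I(\pi;O)+\log2)/\log|S|$.
\end{itemize}

We also need the following lemma, whose proof is in the Addendum. Part (d), and the use of a weak side channel to control its error terms, are modeled on the theory of random linear estimation with independent Gaussian matrix entries \cite{BMDK}. In our application the number of Gaussian coefficients stays bounded while the dimension grows, and Corollary \ref{mixing} takes the place of independence. Below, $\Tr$ and $\|\cdot\|_\HS$ are the unnormalized trace and Hilbert--Schmidt norm of real linear operators.

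\begin{lemma}\label{channel}
Let $\xi$ be a finitely supported random vector in a Euclidean space. Let $\Theta_l$ be finitely many linear maps from that space to a Euclidean space of dimension $D$. Let $g,G,G'$ be standard Gaussian vectors, independent of each other and of $\xi$. For $s>0$ and $t\ge0$ put
\begin{gather*}
\Theta=\sum_lg_l\Theta_l,\qquad O=\sqrt t\,\Theta\xi+G,\qquad O'=\sqrt s\,\xi+G',\\
\bA=\Cov(\xi\mid g,O,O'),\qquad\bB=\Theta\bA\Theta^T,\qquad\bC=\sum_l\Theta_l\bA\Theta_l^T .
\end{gather*}
Then:
\begin{itemize}
\item[(a)] $\partial_tI(\xi;O\mid g,O')=\frac12\E\Tr\bB$.
\item[(b)] $\partial_s\E\Tr\bA=-\E\|\bA\|_\HS^2$, $\ \partial_t\E\Tr\bA=-\E\|\Theta\bA\|_\HS^2$, $\ \partial_t\E\Tr\bB=-\E\|\bB\|_\HS^2$.
\item[(c)] $t\,\E\Tr\bB\le D$ and $\E(t\Tr\bB-D)_+\le\sqrt{2D}$.
\item[(d)] $\E\Tr\bB=\E\Tr\bC-t\,\E\Tr(\bC\bB)-t\,\E\sum_l\Tr\big((\Theta\bA\Theta_l^T)^2\big)$.
\end{itemize}
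\end{lemma}

\subsection{Construction of the perturbation}
Fix an $n$-tuple $y$ of self-adjoint contractions in $\cA$ and an integer $a\ge10$. Put $b=a+7$, let $b'$ be as in Section 6, and put $a'=a+b'+2$. Apply Corollary \ref{scale} with exponent $a'+1$ and with $r\ge\max(m^6,r_0(m,b))$. The resulting $m$ can be made as large as we wish in terms of $n$ and $a$, and we use this without comment. Write $\sigma=1/\log m$ and $d=N^2$.

Take maximal subsets $S_N\subset\Omega_N$ satisfying \eqref{separated}, along a subsequence that realizes $H(W,1/m)$. Apply Lemma \ref{gap}. We obtain $V$, $\nu$ and the $p_\pi$, and along a subsequence
\begin{equation}\label{size}
|S_N|\ge e^{(P_*+\sigma)d}.
\end{equation}
All limits in $N$ are taken along this subsequence.

Let $e_{\alpha\beta}$ be the matrix units of $M_r$. Let $l=(j,\alpha,\beta,\omega,i,u,u')$ range over $j\le n$, $\alpha,\beta\le r$, $\omega\in\{1,\ii\}$, $i\le m$ and $u,u'\in\operatorname{supp}\nu$. This index set does not depend on $N$. With independent standard Gaussians $g_l$, define $z=(z_1,\dots,z_n)$ in $\cA_r$ by
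\[
z_j=\sum_{l=(j,\dots)}g_l\sqrt{\frac{\nu(u)\nu(u')}{2rm}}\;\omega\,e_{\alpha\beta}\,u\,w_i\,u' .
\]
Let $z^\flat$ be obtained by truncating the real and imaginary parts of each $z_j$ to $[-m,m]$. Our perturbation will be
\[
y_g=y+m^{-2}\re z^\flat
\]
for a suitable value of $g$. Note that $\|y_g-y\|\le1/m$.

Give tuples of matrices the real Euclidean norm $|x|^2=d\sum_i\|x_i\|_2^2$. Let $\pi$ be uniform on $S_N$ and independent of $g$. Put $\xi=m^{-1/2}\pi(W)$, so that $|\xi|^2=d$.

The tuple $\pi(z)$ is not a fixed linear function of $\xi$, because $\pi(u)$ and $\pi(u')$ vary with $\pi$. To remedy this, we first observe $O_0=m^{a'}\pi(V,y)+G_0$, with independent standard Gaussian noise $G_0$. Let $\hat\pi$ be a conditionally independent copy of $\pi$ given $O_0$. Put $\cF=(O_0,\hat\pi)$ and $p=p_{\hat\pi}$. The space $\cH=(pM_Np)^n$ has real dimension $D=2n(\tr p)^2d$. Define $\Theta_l:M_N^m\to\cH$ by
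\[
\Theta_lx=\sqrt{\frac{\nu(u)\nu(u')}{2r}}\;\omega\,e_{\alpha\beta}\,p\,\hat\pi(u)\,x_i\,\hat\pi(u')\,p,
\]
placed in the $j$th coordinate. We have $\sum_l\Theta_l^T\Theta_l\le n$. We use the notation of Lemma \ref{channel} conditionally on $\cF$, for
\begin{equation}\label{range}
0<s\le1/m,\qquad0\le t\le m^{2a}.
\end{equation}
Expectations include the average over $\cF$.

\begin{lemma}\label{freeze}
We have
\[
\E|\pi(y)-\hat\pi(y)|^2\le m^{-2a-4}d,\qquad\E|\Theta\xi-p\pi(z^\flat)p|^2\le m^{-2a-1}d.
\]
\end{lemma}

\begin{proof}
Let $k=|V|+n\le\log^2m$. The estimator $m^{-a'}O_0$ of $\pi(V,y)$ has mean square error $2km^{-2a'}d$. The conditional mean does at least as well, so
\[
\E|\pi(V,y)-\hat\pi(V,y)|^2\le4km^{-2a'}d.
\]
This gives the first bound.

Since $p$ commutes with $M_r$, we have $\Theta\xi=p\hat zp$, where $\hat z$ is $\pi(z)$ with $\pi(u),\pi(u')$ replaced by $\hat\pi(u),\hat\pi(u')$. Each word has at most $L=m^{b'}$ letters from $(V,V^*)$, and $\pi=\hat\pi$ on $\cW$. Averaging over $g$ first, we find
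\[
\E\|\hat z_j-\pi(z_j)\|_2^2\le4L^2\,\E\|\pi(V)-\hat\pi(V)\|_2^2\le16km^{-2a-4}.
\]

The coefficients $c_l$ of the $g_l$ in $z_j$ satisfy $\sum c_l^*c_l=\sum c_lc_l^*=1$. So $\re\pi(z_j)$ and $\im\pi(z_j)$ have the form $x=\sum g_lx_l$ with $x_l=x_l^*$ and $\sum x_l^2\le1$. For such sums the noncommutative Khintchine inequality \cite{Bu} gives $\E\tr x^{2q}\le(2q-1)!!$. Taking $q=a+3$ yields $\E\|\pi(z_j-z_j^\flat)\|_2^2=O_a(m^{-2a-4})$. The second bound follows.
\end{proof}

\subsection{Estimates for the channel}
Put $\kappa=\Tr\bA/(2d)$, a random number in $[0,1/2]$. We first show that the observations seldom determine $\pi$.

\begin{lemma}\label{spread}
For large $N$, uniformly in the range \eqref{range},
\[
\mathbb P(\kappa<m^{-4})\le17\log m/m.
\]
\end{lemma}

\begin{proof}
Fix $g$. The tuple $(V,e^{\ii y},e^{\ii\re z^\flat/m},e^{\ii\im z^\flat/m})$ consists of at most $\log^2m$ unitaries. Partition $S_N$ into the least possible number of cells on which it varies by at most $m^{-a'-1}$. By Corollary \ref{scale}, there are at most $e^{(P_*+\sigma/2)d}$ cells once $N$ is large in terms of $g$. Let $J$ be the cell of $\pi$. By \eqref{size} and dominated convergence in $g$, we have $|J|\ge e^{\sigma d/4}$ with probability $1-o(1)$.

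Choose a point $\pi_J$ in each cell. Apply the chain rule to $O_0,\hat\pi,O',O$, in that order; the term for $\hat\pi$ vanishes. For the other three use (I1), with $F_0$ equal to $m^{a'}\pi_J(V,y)$, to $0$, and to $\sqrt t\,p\pi_J(z^\flat)p$. On a cell, $\pi(V,y)$ varies by at most $2m^{-a'-1}$ and $\pi(z^\flat)$ by at most $4m^{-a'}$. With Lemma \ref{freeze} we get
\[
I(\pi;\cF,O',O\mid g,J)\le\Big(\frac{2\log^2m}{m^2}+\frac1{2m}+\frac1m+16n\,m^{2a-2a'}\Big)d\le\frac{2d}m .
\]
Now apply (I2) in each cell. Any guess of $\pi$ from $(g,\cF,O,O')$ is correct with probability at most $8/(m\sigma)+o(1)$. So the conditional law of $\pi$ has an atom of mass above $1/2$ with probability at most $16/(m\sigma)+o(1)$.

If there is no such atom, two independent samples from this law differ with probability at least $1/2$. When they differ, the corresponding values of $\xi$ are at squared distance at least $d/(4m^3)$, by \eqref{separated}. Hence $\Tr\bA\ge d/(16m^3)$, and $\kappa\ge m^{-4}$.
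\end{proof}

\begin{lemma}\label{flat}
Pointwise on the probability space,
\[
\|\bC-\kappa1_\cH\|_\HS\le2\sqrt{nm}\,m^{-b}\|\bA\|_\HS,\qquad
\sum_l\Tr\big((\Theta\bA\Theta_l^T)^2\big)\le\frac nr\|\Theta\bA\|_\HS^2 .
\]
\end{lemma}

\begin{proof}
The operator $\bC$ is the direct sum of $n$ equal blocks. We compute one of them in three steps. First, sum the diagonal blocks $\bA_{ii}$ of $\bA$ and average over conjugation by $\omega$. The result is a complex linear operator $Q\in M_N\otimes M_N^{\rm op}$ with $\tr Q=\kappa$ and $\|Q\|_\HS\le\sqrt m\|\bA\|_\HS$.

Next, average over $u,u'$ and compress. As $\nu$ is invariant under the adjoint, this gives $(T\otimes T)(Q)$, where $T(c)=p\Psi_{\hat\pi}(c)p$. Let $T_0(c)=(\tr c)p$. Both $T$ and $T_0$ are contractions of $L^2(M_N)$, and $\|T-T_0\|\le m^{-b}$ by Corollary \ref{mixing}. Hence $(T\otimes T)(Q)$ is within $2m^{-b}\|Q\|_\HS$ of $\kappa\,p\otimes p$.

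Last, the sum over $\alpha,\beta$ applies the map $K\mapsto r^{-1}\sum e_{\alpha\beta}Ke_{\beta\alpha}$. This is an orthogonal projection for $\|\cdot\|_\HS$ which fixes the identity. The first bound follows.

For the second, write $\Theta_l=r^{-1/2}e_{\alpha\beta}\Theta_{l'}$, where $l'$ omits $\alpha$ and $\beta$. Then $\sum_{l'}\Theta_{l'}^T\Theta_{l'}\le n$. Left multiplication by the $e_{\alpha\beta}$ identifies $\cH$ with $\mathbb R^r\otimes\cH'$. If $K=\Theta\bA\Theta_{l'}^T$ has blocks $K_{\alpha\beta}$, then
\[
\frac1r\sum_{\alpha,\beta}\Tr\big((Ke_{\beta\alpha})^2\big)=\frac1r\sum_{\alpha,\beta}\Tr(K_{\alpha\beta}^2)\le\frac1r\|K\|_\HS^2 .
\]
Sum over $l'$.
\end{proof}

\begin{lemma}\label{capacity}
For large $N$ there is an $s\in(0,1/m]$ such that, at $t=m^{2a}$,
\[
I(\pi;O\mid\cF,g,O')\ge(2a-7)\,nd\log m .
\]
\end{lemma}

\begin{proof}
Let $\langle\cdot\rangle$ denote the expectation followed by the average over $0<s\le1/m$ and $m^6\le t\le m^{2a}$, for the probability measure proportional to $ds\,dt/t$. We have $\Tr\bA\le d$ and $\E\Tr\bB\le\E|\Theta\xi|^2\le nd$. Integrating the three formulas of Lemma \ref{channel}(b) gives
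\begin{equation}\label{averages}
\langle\|\bA\|_\HS^2\rangle\le md,\qquad\langle t\|\Theta\bA\|_\HS^2\rangle\le d,\qquad\langle t^2\|\bB\|_\HS^2\rangle\le m^{2a}nd .
\end{equation}

Put $Z=D-t\Tr\bB$ and $\bC_0=\bC-\kappa1_\cH$. Lemma \ref{channel}(d) says that
\[
\langle\kappa Z\rangle=\Big\langle\Tr\bB-\Tr\bC_0+t\Tr(\bC_0\bB)+t\sum_l\Tr\big((\Theta\bA\Theta_l^T)^2\big)\Big\rangle .
\]
The first term is at most $2nm^{-6}d$ by Lemma \ref{channel}(c). By Lemma \ref{flat}, \eqref{averages} and Cauchy--Schwarz, each of the next two is at most $2nm^{a+1-b}d=2nm^{-6}d$. The last is at most $nd/r\le nm^{-6}d$. So $\langle\kappa Z\rangle\le7nm^{-6}d$.

We also have $Z\le2nd$, and the negative part of $Z$ has mean $o(d)$ by Lemma \ref{channel}(c). Split according to whether $\kappa\ge m^{-4}$, and use Lemma \ref{spread}:
\[
\langle Z\rangle\le7nm^{-2}d+34nd\log m/m+o(d).
\]
Since $D\ge2n(1-2m^{-b})d$, we conclude that $\langle t\Tr\bB\rangle\ge2nd(1-m^{-1/2})$. By Lemma \ref{channel}(a), the average over $s$ of the information at $t=m^{2a}$ is at least $(a-3)\log m\,\langle t\Tr\bB\rangle$. This proves the lemma.
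\end{proof}

\begin{lemma}\label{perturb}
Let $\eta=m^{-a-2}$. For some $g$,
\[
\K_\eta(y_g:X)\ge\frac{a-9}{a+2}\,n|\log\eta| .
\]
\end{lemma}

\begin{proof}
Put $K_N(g)=K_\eta\{\pi(y_g):\pi\in S_N\}$. For each $g$, partition $S_N$ into cells on which $\pi(y_g)$ varies by at most $\eta$ and $\pi(\im z^\flat)$ by at most $m^{-a}$. This needs at most $K_N(g)(5m^{a+1})^{nd}$ cells. Let $J$ be the cell of $\pi$, choose a point $\pi_J$ in each cell, and put
\[
F_0=p\Big(m^2\big(\pi_J(y_g)-\hat\pi(y)\big)+\ii\,\pi_J(\im z^\flat)\Big)p .
\]
Since $z^\flat=m^2(y_g-y)+\ii\im z^\flat$, Lemma \ref{freeze} gives $m^{2a}\E|\Theta\xi-F_0|^2\le Cnd$. Conditioning on $J$ lowers the information by at most the logarithm of the number of cells. So at $t=m^{2a}$, (I1) gives
\[
I(\pi;O\mid\cF,g,O')\le\E\log K_N(g)+(a+1)nd\log m+Cnd .
\]
Comparing with Lemma \ref{capacity}, we find $\E\,d^{-1}\log K_N(g)\ge(a-9)n\log m$ for large $N$.

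The integrand is bounded uniformly in $g$ and $N$, because $\|y_g\|\le2$. The law of $g$ does not depend on $N$. By the reverse Fatou lemma, some $g$ has $H(y_g,\eta)\ge(a-9)n\log m$.
\end{proof}

Let $\mathcal Y_n$ be the set of $n$-tuples of self-adjoint contractions in $M$. It is complete for $\|\cdot\|_2$.

\begin{theorem}\label{generic}
If $M$ is a $\II$ factor with $h(M)=\infty$, then for every $n$ the tuples $Y$ with $\delta_0(Y:M)=n$ are comeagre in $\mathcal Y_n$.
\end{theorem}

\begin{proof}
Use the cutoff $R=2$. For $\varepsilon>0$ let $\mathcal O_\varepsilon$ be the set of $Y\in\mathcal Y_n$ such that $\K_\eta(Y:X)>(n-\varepsilon)|\log\eta|$ for some $\eta<\varepsilon$. By Kaplansky's theorem, the self-adjoint tuples $y$ in $\cA$ of norm less than $1$ have dense image in $\mathcal Y_n$. Apply Lemma \ref{perturb} to such a $y$, with $a$ and then $m$ large. By (P4), $y_g$ is an interior point of $\mathcal O_\varepsilon$, and it is within $1/m$ of $y$. Thus each $\mathcal O_\varepsilon$ has dense interior. On $\bigcap_j\mathcal O_{1/j}$ we have $\delta_0(Y:M)\ge n$, and (P1) gives equality.
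\end{proof}

\section{The General Result}

It remains to fill in the intermediate values. Although $\delta_0$ is very discontinuous for $\|\cdot\|_2$, it is continuous under perturbations of small rank.

\begin{lemma}\label{path}
Let $Z,Y$ be self-adjoint $n$-tuples in $M$, and let $(p_t)$ be an increasing family of projections with $\tau(p_t)=t$. Then $t\mapsto\delta_0(Z+p_tYp_t:M)$ is $4n$-Lipschitz.
\end{lemma}

\begin{proof}
The support of $p_typ_t-p_syp_s$ has trace at most $2|t-s|$. Apply (P1)--(P3).
\end{proof}

\begin{theorem}\label{main}
If every $\II$ factor direct summand of $M$ is strongly $1$-bounded, then $\cD(M)=\{\Delta(M)\}$. Otherwise $\cD(M)=[\Delta(M),\infty)$.
\end{theorem}

\begin{proof}
The first assertion is Corollary \ref{sb} together with \eqref{jung}. For the second, let $e$ be a central projection such that $Me$ is a $\II$ factor with $h(Me)=\infty$, and put $\alpha=\tau(e)$. For each $n$, Theorem \ref{generic} gives an $n$-tuple $Y$ in $Me$ with $\delta_0(Y:Me)=n$. The algebra $M(1-e)$, if nonzero, has microstates of all large sizes. Taking direct sums with a single such microstate of each size shows that $\delta_0(Y:M)\ge\alpha^2n$.

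Let $X$ be any generating tuple of $M$, and let $p_t$ increase from $0$ to $e$. All the tuples $(X,p_tYp_t)$ generate $M$. By Lemma \ref{path} their dimension passes continuously from $\delta_0(X)$ to a value at least $\alpha^2n$. As $n$ is arbitrary, $[\delta_0(X),\infty)\subset\cD(M)$. Now take $X$ from Theorem \ref{attained} and use \eqref{jung}.
\end{proof}

\begin{theorem}\label{ntuples}
Let $M$ be a $\II$ factor that is not strongly $1$-bounded, and let $n\ge2$. The $n$-tuples which generate $M$ and have $\delta_0=n$ are comeagre in $\mathcal Y_n$. The set of values of $\delta_0$ on generating $n$-tuples is $[1,n]$.
\end{theorem}

\begin{proof}
The generating tuples form a $G_\delta$ set, since approximating a given element within a given error by some polynomial is an open condition. They are also dense. Indeed, approximate $y_1$ by $\sum_{i\le k}\lambda_ie_{ii}$, with $k\ge2$, distinct $\lambda_i\in(-1,1)$ and orthogonal projections $e_{ii}$ of trace $1/k$. Perturb $y_2$ so that each $e_{11}y_2e_{jj}$, $j\ge2$, has full left and right supports. The polar parts define matrix units, and (G) and Lemma \ref{encode} give a nearby generating pair. The first assertion now follows from Theorem \ref{generic}.

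So the value $n$ occurs, and the value $1$ occurs by Lemma \ref{minimal}. No value outside $[1,n]$ is possible. For the values in between, fix $Y$ with $\delta_0(Y:M)=n$ and a large $k$. Choose $k\times k$ matrix units whose diagonal commutes with $y_1$. Let $x$ be as in Lemma \ref{encode} with $c_i=0$ for $i>2$, and put $x'=\sum_{j\ge2}(e_{1j}+e_{j1})$. Let $p_t$ increase from $0$ to $1-e_{11}$. The tuples
\[
X_t=(x,\ x'+p_ty_2p_t,\ p_ty_3p_t,\dots,p_ty_np_t)
\]
all generate $M$, and $\delta_0(X_t)$ is continuous. The tuple $X_0$ is polynomial in the matrix units and $c_1,c_2$, so $\delta_0(X_0)\le1+4/k$.

At the other end, the $e_{ij}$ and the $p_ty_jp_t$, $j\ge2$, are obtained from $X_t$ as in (P2). By (P3), adjoining $y_2,\dots,y_n$ raises the dimension by at most $4(n-1)/k$. Adjoining $y_1$ raises it by at most $1/k$. To see this, note that once microstates for the $e_{ii}$ are known within $\epsilon$, those for $y_1$ lie within $O(k\epsilon)$ of a real subspace of dimension about $N^2/k$. Hence $\delta_0(X_{1-1/k})\ge n-4n/k$. Let $k\to\infty$.
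\end{proof}

\section{Consequences and a Final Remark}

For factors, Theorems \ref{main} and \ref{ntuples} describe strong $1$-boundedness in terms of $\delta_0$ alone.

\begin{corollary}
For a $\II$ factor $M$ the following are equivalent.
\begin{itemize}
\item[(i)] $M$ is strongly $1$-bounded.
\item[(ii)] $\delta_0$ is the same on all generating tuples.
\item[(iii)] $\delta_0$ is bounded on the generating tuples.
\item[(iv)] No generating pair has $\delta_0=2$.
\end{itemize}
\end{corollary}

The permanence properties of $h$ therefore pass to factors whose generators all have dimension one. For instance, $h$ is subadditive for two subalgebras with diffuse intersection \cite[Lemma A.12]{H}. This gives the next statement, which answers for subfactors a question recorded in \cite[\S1.1]{HJK}.

\begin{corollary}
Suppose $M$ is generated by two $\II$ subfactors with diffuse intersection, and each subfactor has $\delta_0\le1$ on all of its generating tuples. Then $M$ is strongly $1$-bounded. In particular $M$ is not a free group factor.
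\end{corollary}

Voiculescu's original dimension $\delta$ and his non-microstates dimension $\delta^*$ satisfy $\delta_0\le\delta\le\delta^*\le n$ on $n$-tuples; the middle inequality follows from \cite{BCG}. So Theorem \ref{ntuples} also has the following consequence.

\begin{corollary}
In a $\II$ factor that is not strongly $1$-bounded, a generic $n$-tuple has $\delta=\delta^*=n$. Neither number is independent of the generators.
\end{corollary}

Finally, we mention two things that are not proved here. Our tuples have large covering numbers along a sequence of scales, which is what the $\limsup$ in the definition of $\delta_0$ requires. We make no claim about the variant defined by a $\liminf$. Nor do we decide whether some factor has $0<h(M)<\infty$. If one does, an infinite direct sum of strongly $1$-bounded factors can fail to be strongly $1$-bounded \cite[\S4]{HJK}. This is why Theorem \ref{main} is stated in terms of the summands.

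\section{Addendum}

We prove Lemma \ref{channel}. For a positive definite operator $\Sigma$, let $\mathcal I(\Sigma)=I(\xi;\Sigma^{1/2}\xi+G')$, and let $\bA_\Sigma$ be the conditional covariance of $\xi$ given this observation. The function $\mathcal I$ is smooth, and for symmetric $K,K'$
\begin{equation}\label{hessian}
d\mathcal I(\Sigma)[K]=\tfrac12\E\Tr(\bA_\Sigma K),\qquad
d^2\mathcal I(\Sigma)[K,K']=-\tfrac12\E\Tr(\bA_\Sigma K\bA_\Sigma K').
\end{equation}
These are the standard formulas for the gradient and Hessian of mutual information in a Gaussian channel \cite{PP,RPD}.

\begin{proof}[Proof of Lemma \ref{channel}]
For fixed $g$, the statistic $\sqrt s\,O'+\sqrt t\,\Theta^TO$ is sufficient. So the pair $(O,O')$ is equivalent to the channel above with $\Sigma=s+t\Theta^T\Theta$. Parts (a) and (b) follow from \eqref{hessian} by taking $K,K'\in\{1,\Theta^T\Theta\}$. Since $\xi$ is bounded, all derivatives that occur grow at most polynomially in $g$, and they may be integrated in $g$.

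Given $g$ and $O$ we have $\sqrt t\,\Theta\xi=O-G$. Hence $t\Tr\bB\le\E(|G|^2\mid g,O,O')$. As $|G|^2$ has mean $D$ and variance $2D$, part (c) follows.

For (d), put $f(g)=\mathcal I(s+t\Theta^T\Theta)$ and $K_l=\Theta_l^T\Theta+\Theta^T\Theta_l$. With expectations taken at fixed $g$, \eqref{hessian} gives
\[
\sum_lg_l\partial_lf=t\,\E\Tr\bB,\qquad
\partial_l^2f=t\,\E\Tr(\Theta_l\bA\Theta_l^T)-\frac{t^2}2\E\Tr(\bA K_l\bA K_l).
\]
Moreover
\[
\tfrac12\Tr(\bA K_l\bA K_l)=\Tr(\Theta_l\bA\Theta_l^T\bB)+\Tr\big((\Theta\bA\Theta_l^T)^2\big).
\]
Gaussian integration by parts gives $\E\sum_lg_l\partial_lf=\E\sum_l\partial_l^2f$. Dividing by $t$ proves (d) for $t>0$. For $t=0$ it holds because $\bA$ is then independent of $g$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BMDK} Barbier, J., Macris, N., Dia, M. and Krzakala, F., {\it Mutual information and optimality of approximate message-passing in random linear estimation}, IEEE Trans. Inform. Theory 66 (2020), 4270--4303.

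\bibitem{BCG} Biane, P., Capitaine, M. and Guionnet, A., {\it Large deviation bounds for matrix Brownian motion}, Invent. Math. 152 (2003), 433--459.

\bibitem{Bu} Buchholz, A., {\it Operator Khintchine inequality in non-commutative probability}, Math. Ann. 319 (2001), 1--16.

\bibitem{Ge} Ge, L., {\it Applications of free entropy to finite von Neumann algebras, II}, Ann. of Math. 147 (1998), 143--157.

\bibitem{GS} Ge, L. and Shen, J., {\it On free entropy dimension of finite von Neumann algebras}, Geom. Funct. Anal. 12 (2002), 546--566.

\bibitem{Haa} Haagerup, U., {\it The Grothendieck inequality for bilinear forms on $C^*$-algebras}, Adv. Math. 56 (1985), 93--116.

\bibitem{H} Hayes, B., {\it 1-bounded entropy and regularity problems in von Neumann algebras}, Int. Math. Res. Not. (2018), 57--137.

\bibitem{HJK} Hayes, B., Jekel, D. and Kunnawalkam Elayavalli, S., {\it Property (T) and strong 1-boundedness for von Neumann algebras}, arXiv:2107.03278.

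\bibitem{J1} Jung, K., {\it The free entropy dimension of hyperfinite von Neumann algebras}, Trans. Amer. Math. Soc. 355 (2003), 5053--5089; arXiv:math/0112039.

\bibitem{J2} Jung, K., {\it A free entropy dimension lemma}, Pacific J. Math. 211 (2003), 265--271.

\bibitem{J3} Jung, K., {\it Strongly 1-bounded von Neumann algebras}, Geom. Funct. Anal. 17 (2007), 1180--1200.

\bibitem{JS} Jung, K. and Shlyakhtenko, D., {\it All generating sets of all property T von Neumann algebras have free entropy dimension $\le1$}, arXiv:math/0603669.

\bibitem{O1} OpenAI, {\it An isomorphism of the free group factors}, preprint, September 2026, github.com/openai/math.

\bibitem{O2} OpenAI, {\it Relative generation and the generator problem for finite factors}, preprint, September 2026, github.com/openai/math.

\bibitem{PP} Payar\'o, M. and Palomar, D. P., {\it Hessian and concavity of mutual information, differential entropy, and entropy power in linear vector Gaussian channels}, IEEE Trans. Inform. Theory 55 (2009), 3613--3628.

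\bibitem{RPD} Reeves, G., Pfister, H. D. and Dytso, A., {\it Mutual information as a function of matrix SNR for linear Gaussian channels}, Proc. IEEE Int. Symp. Inform. Theory, 2018.

\bibitem{Sz} Szarek, S., {\it Metric entropy of homogeneous spaces}, Banach Center Publ. 43 (1998), 395--410.

\bibitem{V2} Voiculescu, D., {\it The analogues of entropy and of Fisher's information measure in free probability theory, II}, Invent. Math. 118 (1994), 411--440.

\bibitem{V3} Voiculescu, D., {\it The analogues of entropy and of Fisher's information measure in free probability theory, III: The absence of Cartan subalgebras}, Geom. Funct. Anal. 6 (1996), 172--199.

\bibitem{W} Willig, P., {\it Generators and direct integral decompositions of $W^*$-algebras}, T\^ohoku Math. J. 26 (1974), 35--37.

\end{thebibliography}
\end{document}
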